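# Finitely presented complex hyperbolic groups whose limit set is the whole sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a discrete subgroup of $PU(2,1)$ that has infinite covolume, is isomorphic to a free product of finitely many copies of $\mathbb Z$ and $\mathbb Z^2$, and has the whole 3-sphere as its limit set. It is an algebraic limit of isomorphic discrete groups whose limit sets have measure zero. The same abstract group has a discrete embedding whose limit set is nowhere dense and of positive measure. Thus the Ahlfors measure alternative fails in the complex hyperbolic plane.

## 1. Introduction

A complete complex hyperbolic surface is a quotient $\mathbb H^2_{\mathbb C}/G$ by a discrete torsion-free group $G\subset PU(2,1)$. The sphere at infinity $S^3$ splits into the limit set $\Lambda(G)$ and the discontinuity set $\Omega(G)$. Deformations of the surface are described by the Teichmüller space $\mathcal T(G)$ of conjugacy classes of discrete faithful representations. If $G$ is geometrically finite, then either it is a lattice or $\Lambda(G)$ has measure zero.

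In real hyperbolic 3-space, the geometrically infinite case is also understood. Free groups and surface groups can degenerate until the limit set fills the sphere. The limit set of a finitely generated group is either the sphere or a null set, as Ahlfors conjectured [Ag, CG, Ca].

Much less is known in $PU(2,1)$. Kapovich found finitely generated non-lattices with limit set $S^3$. They are normal subgroups of lattices and are not finitely presented; see [K1], [K2, Theorem 10.13] and [K3]. After constructing his bending deformations, Apanasov [A] asked for a geometrically infinite group with limit set $S^3$ that is a limit of convex cocompact groups from one Teichmüller space. He also asked whether these could be Schottky groups.

We show that a limit set can grow from a null set to the whole sphere within one Teichmüller space, for a group that is algebraically very close to a Schottky group.

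**Theorem 5.6.** *There are a group $\Gamma$, which is a free product of finitely many copies of $\mathbb Z$ and $\mathbb Z^2$, and discrete faithful representations $\rho_k,\rho:\Gamma\to PU(2,1)$ with $\rho_k\to\rho$, such that every $\Lambda(\rho_k\Gamma)$ has measure zero and $\Lambda(\rho\Gamma)=S^3$. The group $\rho\Gamma$ has critical exponent less than $3$, so it is geometrically infinite.*

We know of no earlier finitely presented non-lattice in $PU(2,1)$ with limit set $S^3$. The filling process can also be stopped part of the way.

**Theorem 5.7.** *The group $\Gamma$ has a discrete faithful representation in $PU(2,1)$ whose discontinuity set is non-empty and whose limit set has positive Lebesgue measure.*

These results do not settle Apanasov's problem in full. Our approximating groups are not convex cocompact, and $\Gamma$ is not free.

In Sections 2 and 3 we find a finitely presented group whose limit set lies in a thin tube about a real circle and runs along all of it. In Section 4 we wind the tube around a real Schottky group. In Section 5 a dilation magnifies the windings into circles that we can position almost at will.

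Several ingredients are borrowed. Normal subgroups of groups with extra cusps were used by Kapovich and Potyagailo [KP] to disprove finiteness theorems in dimension four. We use the Morse theory of Bestvina and Brady [BB], Whitehead's peak reduction, and Klein–Maskit combination [M]. For triangle groups generated by complex reflections of higher order see [PP], and for families of arcs over geodesics of the real plane see [FGW]. Theorem 5.7 has an infinitely generated forerunner in the plane, due to Abikoff [Ab].

## 2. A triangle group of exponent less than three

We use the form $\langle x,y\rangle=x_1\bar y_3+2x_2\bar y_2+x_3\bar y_1$ and write $S^3=\mathcal H\cup\{\infty\}$. The Heisenberg group $\mathcal H=\mathbb C\times\mathbb R$ has the law
$$(\zeta,t)(\zeta',t')=(\zeta+\zeta',\,t+t'+2\operatorname{Im}\zeta\bar\zeta').$$
The point $\infty$ is represented by $e=(1,0,0)$, and $p=(\zeta,t)$ by $\hat p=(-|\zeta|^2+it,\zeta,1)$. The Cygan metric is $d(p,p')=|\langle\hat p,\hat p'\rangle|^{1/2}$, and $|p|=d(p,0)$. Hausdorff dimension refers to $d$ unless we say otherwise.

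For $g\in U(2,1)$ put $|g'(x)|=|\langle g\hat x,e\rangle|^{-1}$, so that $d(gx,gy)^2=|g'(x)||g'(y)|\,d(x,y)^2$. If $g\infty\ne\infty$, put $r_g=|\langle ge,e\rangle|^{-1/2}$. Then
$$|g'(x)|=\frac{r_g^2}{d(x,g^{-1}\infty)^2},\qquad d(gx,g\infty)\,d(x,g^{-1}\infty)=r_g^2.\tag{2.1}$$

We use the following standard facts [G, CI, K3]. A divergent sequence $g_i$ has a subsequence with an attracting and a repelling point. Away from the repelling point, $\|g_ix\|\asymp\|g_i\|\|x\|$ for null vectors $x$. The critical exponent is the exponent of convergence of $\sum\|g\|^{-s}$. It equals $4$ for lattices and bounds the dimension of the conical limit set.

Let $\omega=e^{2\pi i/3}$ and
$$R(\zeta,t)=(\omega\zeta,t),\quad S(\zeta,t)=(1-\zeta,\,t+2\operatorname{Im}\zeta),\quad Z(\zeta,t)=(\zeta,t+3\sqrt3),$$
$$\iota(x_1,x_2,x_3)=(x_3,-x_2,x_1).$$
All four have matrices over $\mathbb Z[\omega]$. Hence the groups
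$$P=\langle R,S\rangle,\quad P^+=\langle P,Z\rangle,\quad \Delta=\langle P,\iota\rangle,\quad \Delta^+=\langle P^+,\iota\rangle$$
are discrete. On $\mathbb C$, the group $P$ acts as the rotation group of the honeycomb whose vertices are the $\zeta\in\mathbb Z[\omega]$ congruent to $0$ or $1$ modulo $1-\omega$.

The element $m=R^2SR^{-1}$ is a screw motion about the vertical line through $w_0=(-1,0)$, with angle $-\pi/3$ and rise $\sqrt3$. So $P^+$ is defined by the relations $R^3=S^2=1$, $m^6=Z^2$, $Z$ central. The element $\sigma=m^3Z^{-1}$ is the half-turn about the same line. The product $\theta=\sigma\iota$ acts on the real axis by $x\mapsto-2-1/x$. It is a horizontal parabolic fixing $w_0$.

Call the points of $\mathcal O=P0$ and $Z\mathcal O$ *centres*. Join them by the $P^+$-translates of the edge from $0$ to $(1,0)$. This makes $\mathcal O$ and $Z\mathcal O$ two disjoint connected trivalent graphs. The points of $\mathcal O$ with $|\zeta|^2<7$ are as follows.
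$$\begin{array}{c|cccc}|\zeta|^2&0&1&3&4\\ \text{number of values of }\zeta&1&3&6&3\\ t \bmod 6\sqrt3&0&0&\pm\sqrt3&3\sqrt3\end{array}\tag{2.2}$$

Say that a null or negative vector $x$ with $x_3=1$ *lies over* a centre $p$ if $|\langle x,\hat p\rangle|<1$.

**Lemma 2.3.** *If $x$ lies over two distinct centres, then either they are adjacent, or they have a common neighbour over which $x$ also lies. The point $w_0$ has distance greater than $1$ from all centres except $0$ and $(-2,0)$, from which it has distance $1$.*

*Proof.* The boundary point with the coordinates $\zeta=x_2$, $t=\operatorname{Im}x_1$ also lies over both centres. So they are at distance less than $2$, and by (2.2) they are adjacent or have a common neighbour. In the second case we may take them to be $(\omega,0)$ and $(\bar\omega,0)$. Their products with $x$ are $A=x_1-1+2x_2\bar\omega$ and $B=x_1-1+2x_2\omega$. Since $\omega A-\bar\omega B=i\sqrt3(x_1-1)$ and $\operatorname{Re}x_1\le0$, we get $|x_1|^2\le|x_1-1|^2-1<1/3$. So $x$ lies over $0$.

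In coordinates centred at $w_0$, the centres over the six nearest vertices are $(e^{-ij\pi/3},(j+3k)\sqrt3)$. This gives the last claim. ∎

Let $\tilde\Delta$ be generated by $P^+$ and $\iota$ subject to $\iota^2=[\iota,R]=(\iota S)^3=1$. These relations hold in $\Delta^+$. Let $\mathcal X$ be the 2-complex whose vertices are the cosets $gP^+$ and whose triangles are the translates of $\{P^+,\iota P^+,S\iota P^+\}$. The link of the vertex $P^+$ is the graph of centres. Call a connected subcomplex *saturated* if it contains all three triangles on each of its edges.

**Lemma 2.4.** *The map $\tilde\Delta\to\Delta^+$ is an isomorphism, and $P^+$ is the stabilizer of $\infty$. So the vertices of $\mathcal X$ are the points of $\Delta^+\infty$. A saturated subcomplex $\mathcal Y\ni\infty$ is simply connected. Each of its other vertices lies in the open unit ball about a neighbour of $\infty$ in $\mathcal Y$.*

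*Proof.* For a negative vector $x$, consider the function $gP^+\mapsto|\langle x,ge\rangle|$. By integrality its values are well ordered. For generic $x$, adjacent vertices have different values.

Suppose an edge path in $\mathcal Y$ has a maximal value at an interior vertex. By Lemma 2.3, we can cancel a backtrack or push the path across one or two triangles, so that this vertex is replaced by lower ones. The process terminates. Hence every loop contracts, and the function has a unique local minimum on $\mathcal Y$.

Take $\mathcal Y=\mathcal X$ and $x$ deep in a horoball at $\infty$. Every coset $gP^+$ with $g\infty=\infty$ is then a local minimum, which proves the first assertion.

Finally, suppose a vertex $y\ne\infty$ of $\mathcal Y$ lies in none of the stated balls. Then $\infty$ is the minimum for points $x$ arbitrarily close to $y$. In the limit, $|\langle\hat y,ge\rangle|\ge1$ for all vertices $g\infty$ of $\mathcal Y$. This fails for $y$ itself. ∎

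The presentation gives a homomorphism $\Delta^+\to\mathbb Z/2$ that kills $\Delta$ but not $Z$. So the stabilizer of $\infty$ in $\Delta$ is $P$. The $\Delta$-translates of the base triangle form a saturated subcomplex $\mathcal X_\Delta$, whose link at $\infty$ is $\mathcal O$.

**Lemma 2.5.** *The set $\Lambda(\Delta)\setminus\{\infty\}$ lies within distance $0.76$ of $\mathcal O$, and all points of $\Lambda(\Delta)\setminus\Delta\infty$ are conical. There is $s_0\in(2,3)$ such that $\sum_{\mathbf v\in\Delta e}\|\mathbf v\|^{-s_0}<\infty$.*

*Proof.* The six second neighbours of $0$ have norm $12^{1/4}>1.861$. The involution $\iota$ sends them to the points $(\omega^j/2,\pm\sqrt3/12)$. Call the $P$-translates of these points *satellites*. Each edge of $\mathcal O$ has two satellites, at distance less than $0.538$ from both its ends. Let $\mathcal K$ be the union of the closed balls of radius $0.52$ about $\mathcal O$ and of radius $0.22$ about the satellites.

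By (2.2), points of $\mathcal O$ at graph distance at least $3$ from $0$ have norm greater than $2.56$. Satellites of edges that contain no neighbour of $0$ have norm greater than $2.15$. Indeed, such a satellite has $|\zeta|^2\le7/4$ and $|t|>9$, or $|\zeta|^2=13/4$ and $|t|\ge23\sqrt3/12$, or $|\zeta|^2\ge19/4$.

Call a point *free from* $p\in\mathcal O$ if it lies outside the open unit balls about $p$ and its three neighbours. We have shown:

(2.6) *A point of $\mathcal K$ that is free from $0$ lies within $0.52$ of a second neighbour of $0$, or has norm at least $1.93$.*

Since $0.52/(1.861\cdot1.341)<0.22$ and $1/1.93<0.52$, the involution $\iota$ maps every such point into $\mathcal K$.

Given $x$ at distance less than $1$ from $\mathcal O$, move a nearest centre to $0$ by an element of $P$ and apply $\iota$. Call this a *descent*. As $\iota$ fixes the neighbours of $0$, the result is either $\infty$ or free from $0$. By Lemma 2.4, a descent applies to each finite point of $\Delta\infty$, and it decreases the integer $|\langle\mathbf v,e\rangle|^2$. By induction all these points lie in $\mathcal K$, and hence so does $\Lambda(\Delta)\setminus\{\infty\}$.

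A limit point $x\notin\Delta\infty$ descends forever, with expansion at each step. The inverse of a descent is non-expanding on the ball of radius $0.3$ about the descended point. So each composite $h$ of descents satisfies $d(hx,h\infty)\ge0.3$, and $x$ is conical.

For $x\in\mathcal K$, let $\Sigma_s(x)=\sum d(x,p)^{-2s}$, summed over those $p\in\mathcal O$ from which $x$ is free. Reversing descents shows that the sum of $|\langle\mathbf v,e\rangle|^{-s}$ over the $P$-orbits of finite points of $\Delta\infty$ is at most $\sum_k(\sup\Sigma_s)^k$. For $s>2$, its convergence implies that of $\sum\|\mathbf v\|^{-s}$. Since $\Sigma_{5/2}$ is bounded, Hölder's inequality reduces the lemma to showing $\sup\Sigma_3<1$.

We may assume that either (I) $|x|\le0.52$, or (II) $x$ lies within $0.22$ of a satellite of an edge at $0$. Write $x=(\zeta,t)$. The centre $0$ and its neighbours do not contribute. The other contributions are bounded as follows.

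| centres $p$ | (I) | (II) |
|---|---|---|
| the six second neighbours | 0.42 | 0.12 |
| the six with $\lvert\zeta_p\rvert=2$, $t_p=\pm3\sqrt3$ | 0.12 | 0.12 |
| the others with $\lvert\zeta_p\rvert\le2$ | 0.17 | 0.17 |
| those with $\lvert\zeta_p\rvert^2\ge7$ | 0.23 | 0.32 |

The three entries $0.12$ follow from the estimates behind (2.6), since $6\cdot1.93^{-6}<0.12$.

In the third row, $|\zeta|\le0.72$ and $|t|\le0.58$ give $|\operatorname{Im}\langle\hat x,\hat p\rangle|>5.5$. The contribution is thus at most $26\sum_{k\ge0}(5.5+10k)^{-3}<0.17$.

For the first entry put $r=|\zeta|$ and $A=0.96+r^2/4$. Projecting $\langle\hat x,\hat p\rangle$ to the direction of $\langle\hat0,\hat p\rangle$ gives
$$|\langle\hat x,\hat p\rangle|\ge2\sqrt3\,(A-r\cos\vartheta_p).$$
The angles $\vartheta_p$ form two triples, each equally spaced. The function $(A-r\cos\vartheta)^{-3}$ has non-negative Fourier coefficients. So the contribution is at most
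$$2(2\sqrt3)^{-3}\big[(A-r)^{-3}+2(A+r/2)^{-3}\big].$$
This increases with $r$ and is less than $0.42$ at $r=0.52$.

In the last row put $D=|\zeta-\zeta_p|^2$. The centres over one vertex $\zeta_p$ contribute at most $D^{-3}+(3\sqrt3)^{-1}D^{-2}$. Let $b=|\zeta|/\sqrt7$. Averaging over rotations of order three, as above, gives
$$\sum D^{-2}\le\tfrac13\big[(1-b)^{-4}+2(1+b+b^2)^{-2}\big]\sum|\zeta_p|^{-4}.$$
The Epstein sum of $|\zeta|^{-4}$ over $\mathbb Z[\omega]\setminus\{0\}$ is $7.7111\ldots$, so
$$\sum|\zeta_p|^{-4}=\tfrac59\cdot7.7111\ldots-\big(3+\tfrac69+\tfrac3{16}\big)<0.43.$$
Using $D\ge(\sqrt7-|\zeta|)^2$, the row is bounded by $1.24\cdot0.43\cdot0.42$ in case (I) and by $1.56\cdot0.43\cdot0.47$ in case (II).

Both columns have sum less than $1$. ∎

## 3. A finitely presented group along a real circle

We need a subgroup of $\Delta^+$ that contains $\theta$ and still has small exponent. Let $M$ be a large multiple of $3$. Let $\Delta_M\subset\Delta$ consist of the elements congruent to $1$ or $\iota$ modulo $M$, up to units. Put $P_M=P\cap\Delta_M$ and $\hat\Delta=\langle\Delta_M,\sigma\rangle$. Note that $\sigma$ normalizes $P_M$.

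**Lemma 3.1.** *For large $M$ we have $\sum_{g\in\hat\Delta}\|g\|^{-s_0}<\infty$ and $\dim\Lambda(\hat\Delta)\le s_0$.*

*Proof.* Let $g\in\Delta_M\setminus P$ satisfy $|\langle ge,e\rangle|<M-1$. Then $\langle ge,e\rangle$ is a unit. By Lemma 2.4 and integrality, $g^{-1}\infty$ is a centre, and it is congruent to $0$. The translation by this centre lies in $P_M$, so $g\in P_M\iota P_M$.

Choose representatives for the cosets $P_Mg$ in $\Delta_M\setminus P$. They may be taken to be the elements $\iota T$ with $T\in P_M$, together with elements satisfying $r_g^2\le1/(M-1)$. Every element of $\hat\Delta$ has the form
$$q\,\sigma g_1\cdots\sigma g_k\,\sigma^\epsilon,$$
with $q\in\langle P_M,\sigma\rangle$, representatives $g_j$, and $\epsilon\in\{0,1\}$.

Let $B$ and $W$ be the closed neighbourhoods of $\mathcal O$ of radii $1$ and $0.8$. By Lemma 2.3, $\sigma B$ has distance at least $1$ from $\mathcal O$. It therefore has distance at least $0.24$ from $\Lambda(\Delta)$.

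Consider a step $x\mapsto\sigma gx$ with $x\in\sigma B$, and give it the weight $|g'(x)|^{s_0}$. Call the step *short* if $g=\iota T$ and $T^{-1}0$ is a chosen point of $P_M0$ nearest to $x$. Call the other steps *long*.

By (2.1), a long step lands in $\sigma W$. Distinct points of $P_M0$ are at least $\sqrt M$ apart. After we move $x$ into a compact set by $P$, the weights of the long steps are bounded by a constant times a tail of the series in Lemma 2.5. Their total therefore tends to $0$ as $M\to\infty$, uniformly in $x$.

A short step has weight at most $1$ and lands in the closed unit ball about $(-2,0)$. So a run of $j$ short steps is $\theta^jT$. Suppose it starts at $x\in\sigma W$. Then $d(Tx,w_0)\ge0.2$, and $j^{-2}\theta^{-j}e$ tends to a non-zero multiple of $\hat w_0$. Hence the run has weight $O(j^{-2s_0})$.

It follows that the total weight of all sequences of steps from $\sigma0$ is bounded by a convergent geometric series. The sums $\sum_q\|q\hat y\|^{-s_0}$ are bounded for $y\in\mathcal H$, because $s_0>2$. This proves the first claim.

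Let $x$ be a limit point. Pass to a subsequence in which each letter of the above form is constant or diverges. If some letter diverges, then $x$ lies in a translate of $\Lambda(\Delta)$. Otherwise $x$ is given by an infinite word $q\sigma g_1\sigma g_2\cdots$. If $g_j=\iota$ for all large $j$, then $x$ is a translate of $w_0$.

If $g_j\neq\iota$, let $h=(q\sigma g_1\cdots\sigma g_j)^{-1}$. Then $h\infty$ and $hx$ lie in $B$ and $\sigma B$ respectively. Either one of them lies in $W$ or $\sigma W$, or they lie near distinct points of $P_M0$. In both cases $d(hx,h\infty)\ge0.2$. So if this happens infinitely often, $x$ is conical. Thus all but countably many limit points are conical. ∎

Fix such an $M$.

**Lemma 3.2.** *There are a torsion-free subgroup $\hat\Delta'\subset\hat\Delta$ of finite index and a homomorphism $\phi:\hat\Delta'\to\mathbb Z$ that is non-zero on a power of $\theta$. Its kernel $N$ is a free product of finitely many copies of $\mathbb Z$ and $\mathbb Z^2$, with at least one $\mathbb Z^2$.*

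*Proof.* Let $c=e^{i\pi/3}$. By the presentation in Lemma 2.4, the formulas
$$R(z,z')=(\omega z,\omega z'),\quad S(z,z')=(1-z',1-z),\quad Z(z,z')=(z',z),\quad\iota(z,z')=(cz',\bar cz)$$
define an affine action of $\Delta^+$ on $\mathbb C^2$. Its linear parts form a finite group. Choose $\hat\Delta'$ acting by translations, and let $\phi$ be twice the real part of the first coordinate of the translation. We have $\sigma(z,z')=(-2-z,-2-z')$. So $\theta^2$ translates the first coordinate by $2c-2$, which has non-zero real part.

The stabilizer of the edge $\{\infty,0\}$ is $\langle R,\iota\rangle$, and it fixes $(0,0)$. Label the edge $g\{\infty,0\}$ by the first coordinate $z$ of $g(0,0)$, and give it the *height* $2\operatorname{Re}z\in\mathbb Z$. The group $\hat\Delta'$ shifts heights by $\phi$.

The three labels of a triangle form a unit equilateral triangle in $\mathbb Z[\omega]$, so its heights are three consecutive integers. The three triangles on an edge differ by rotations of order three about the label of that edge. Hence every edge is the highest edge of exactly one triangle and the lowest edge of exactly one triangle.

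The complex $\mathcal Y=\hat\Delta\mathcal X_\Delta$ is saturated and has finitely many $\hat\Delta'$-orbits of edges. Let $\mathcal Y_0$ be the graph formed by its edges of heights $-1$ and $0$. Each triangle has either top height at least $1$ or bottom height at most $-2$, and not both. So $\mathcal Y$ is obtained from $\mathcal Y_0$ by successive elementary expansions, and $\mathcal Y_0$ is a tree by Lemma 2.4.

The group $N$ acts on this tree with finitely many orbits of edges and trivial edge stabilizers. A vertex stabilizer in $N$ is the kernel of a non-zero homomorphism from a Heisenberg lattice to $\mathbb Z$, so it is $\mathbb Z^2$. ∎

A *real circle* is the boundary of a totally real geodesic plane. Put $L_0=i\mathbb R\times\{0\}$, so that $\bar L_0=L_0\cup\{\infty\}$ is a real circle.

**Proposition 3.3.** *We have $\dim\Lambda(N)\le s_0$. For each $\varepsilon>0$, some conjugate of $N$ has the following properties.*

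*(a) Each $n\ne1$ satisfies $n\infty\ne\infty$, $r_n<\varepsilon$ and $d(n\infty,L_0)<\varepsilon$.*

*(b) Each point of $L_0$ lies within $\varepsilon$ of $\Lambda(N)$.*

*(c) For each $y\in\mathbb R$, the sum of $r_n^{2s_0}$ over those $n\neq1$ for which $n^{-1}\infty$ has $\operatorname{Im}\zeta\in[y,y+1]$ is less than $\varepsilon$.*

*Proof.* The dimension bound is contained in Lemma 3.1.

Given $\mathbf v\in\Delta^+e$, apply a power of $\theta$ so that $|\langle\mathbf v,\theta^je\rangle|$ is smallest at $j=0$. The points $\theta^{\pm1}\infty$ are $(-2,0)$ and $0$. So $\mathbf v$ represents $\infty$ or a point outside the open unit balls about these two centres. By Lemmas 2.3 and 2.4, this point stays outside a fixed neighbourhood of $w_0$.

Now move $w_0$ to $\infty$, so that $\theta$ becomes a translation along $L_0$. We have just shown that the finite part of $\Lambda(\Delta^+)$ lies at bounded distance from $L_0$. Since $\hat w_0$ is integral, its stabilizer acts on $\mathcal H$ by isometries, and the radii $r_g$ of all other elements are bounded. The stabilizer is therefore a finite extension of $\langle\theta\rangle$, and it meets $N$ trivially.

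A power $\theta^k$ normalizes $N$, so $\Lambda(N)$ comes within a bounded distance of every point of $L_0$. Suppose $n^{-1}\infty$ lies in a fixed bounded set. Choose $g=\theta^{kj}n$ with $g\infty$ also bounded. Then $r_n^2=r_g^2=O(\|g\|^{-1})$, and distinct $n$ give distinct $g$. So the sums in (c) are finite by Lemma 3.1, and uniformly so by periodicity.

Conjugating by a dilation with small factor $\lambda$ multiplies distances by $\lambda$ and the bound in (c) by $O(\lambda^{2s_0-1})$. ∎

## 4. Winding the tube around a real Schottky group

The group $PSL_2(\mathbb R)\subset PU(2,1)$ preserves the real circle $\bar{\mathbb R}$. Writing $x\in\mathbb C^3$ as $\begin{pmatrix}-x_1&x_2\\x_2&x_3\end{pmatrix}$, it acts by $x\mapsto hxh^T$. Its action on $S^3\setminus\bar{\mathbb R}$ is simply transitive. Indeed, the real and imaginary parts of a normalized null vector are a point of $\mathbb H^2_{\mathbb R}$ and a unit tangent vector at that point.

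For distinct $\alpha,\beta\in\bar{\mathbb R}$, put $C(\alpha,\beta)=h\bar L_0$, where $h0=\alpha$ and $h\infty=\beta$. Circles over different geodesics are disjoint outside $\bar{\mathbb R}$.

Let $u,f\in PSL_2(\mathbb R)$ be hyperbolic, with attracting fixed points $0$ and $1$, and repelling fixed points $2$ and $-1$, respectively. Let $v$ be the conjugate of $u$ by $x\mapsto-1/x$. Take the multipliers $\lambda_u,\lambda_f$ so large that $F=\langle u,v,f\rangle$ is a Schottky group whose limit set has box dimension less than $1/2$. Denote its six small ping-pong intervals by $J(u^{\pm1}),J(v^{\pm1}),J(f^{\pm1})$. We also arrange that $1/\log\lambda_u$ and $1/\log\lambda_f$ are rationally independent.

Let $\mathcal E$ be the union of all circles $C(\alpha,\beta)$ with $\alpha,\beta\in\Lambda(F)$. Let $\mathcal E'$ be the union of those that do not join $J(u)$ to $J(v)$. Both sets are compact, and their Riemannian Hausdorff dimension is less than $2$.

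A *block* is a word $\beta_{k,l}=u^{-1}f^lu^{-k}v^k$ with $k,l\ge1$. Its *circle* is
$$C_{k,l}=C\big(u^kf^{-l}u(-1),\,v^k(1)\big).$$
A point $w\in J(f)$ is *admissible* if $w=\pi(1)$, where $\pi$ is a possibly empty product of words $f^i\beta_{k,l}$ with $i\ge1$. The infinite word $\pi fff\cdots$ of such a point uses only the letters $f,u^{-1},v$.

Fix $b=3$. Choose $g_w\in PSL_2(\mathbb R)$, depending continuously on $w\in J(f)$, such that $g_w0=b$, $g_w\infty=w$, and $g_w[-1,1]$ misses the six intervals. Define a representation $\rho_w$ of $H=F*N$ as the identity on $F$ and as conjugation by $g_w$ on $N$.

In the next two lemmas $w$ is admissible, and we conjugate by $g_w^{-1}$. Thus $b=0$, $w=\infty$, and $N$ is in the position of Proposition 3.3. All constants are independent of $w$.

**Lemma 4.1.** *Let $p,q\in L_0$. If $h\in PSL_2(\mathbb R)$ satisfies $|h0|,|h\infty|\ge1$, then $d(hp,q)\ge1/4$. If $\delta\in F\setminus\{1\}$, then $|\langle\delta\hat p,\hat q\rangle|\ge c\|\delta\|$ and $|\langle\delta\hat p,e\rangle|\ge c/\|\delta\|$.*

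*Proof.* Let $h=\begin{pmatrix}A&B\\C&D\end{pmatrix}$, $p=(iy,0)$ and $q=(iz,0)$. Direct computation gives
$$-\langle h\hat p,\hat q\rangle=(B-yzC)^2+(yA-zD)^2+2i(B+yzC)(yA+zD),$$
$$\langle h\hat p,e\rangle=y^2C^2+D^2+2iyCD.$$
Let $\Phi=|\langle h\hat p,\hat q\rangle|$, $M_1=\max(|B|,|yzC|)$ and $M_2=\max(|yA|,|zD|)$. The first formula gives $\Phi\ge\min(M_1,M_2)^2$.

If $|B-yzC|\ge M_1/2$, then $\Phi\ge M_1^2/4$. Otherwise $|B|$ and $|yzC|$ both exceed $M_1/2$, and
$$M_2^2\ge|yzAD|\ge\tfrac12M_1^2|AD/BC|.$$
Together with the symmetric argument, this yields
$$4\Phi\ge B^2\min(1,|AD/BC|),\qquad4\Phi\ge y^2A^2\min(1,|BC/AD|).$$
The hypothesis on $h$ says that $|B|\ge|D|$ and $|A|\ge|C|$. So $4\Phi\ge\max(D^2,y^2C^2)$, which proves the first claim.

For $\delta\in F\setminus\{1\}$, both $\delta$ and $\delta^{-1}$ satisfy the hypothesis. Hence $\|\delta\|\asymp B^2$ and $2|BD|\ge1$. It remains to bound $|AD/BC|=|\delta\infty/\delta0|$ from below.

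If this ratio were very small, the geodesic ray to $w$ and its $\delta$-translate would run close together, in opposite directions, for a long time. The corresponding rays in the Cayley tree of $F$ would then cross an edge in opposite directions. This is impossible, since the word of $w$ never contains both a letter and its inverse. ∎

Let $T\subset\mathcal H$ be the closed $\frac1{20}$-neighbourhood of $L_0$, and $T^+$ its open $\frac16$-neighbourhood. Replacing $p$ by a point within $\frac1{20}$ of it changes the quantities in Lemma 4.1 only by bounded factors. More precisely, the triangle inequality shows that $d(p,\delta^{-1}q)$ is multiplied by at least $0.8$, and $d(p,\delta^{-1}\infty)$ by a factor between $0.95$ and $1.05$. So for small $\varepsilon$ and all $\delta\in F\setminus\{1\}$, $n\in N\setminus\{1\}$,
$$\mathcal E\cap T^+=\emptyset,\qquad\delta T\cap T^+=\emptyset,\qquad n(S^3\setminus T^+)\subset T.\tag{4.2}$$

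**Lemma 4.3.** *For small $\varepsilon$ and all $y\in T$,*
$$\sum_{\delta\ne1,\ n\ne1}|(n\delta)'(y)|^{s_0}\le\tfrac12 .$$
*For each $s>s_0$, the series $\sum_{h\in H}\|\rho_w(h)\|^{-s}$ converges uniformly in admissible $w$.*

*Proof.* Put $\lambda=|\langle\delta\hat y,e\rangle|$ and $r=d(\delta y,L_0)\ge1/6$. Then $\lambda r^2\ge c\|\delta\|$ and $\lambda\ge c/\|\delta\|$. By (2.1) and Proposition 3.3(c),
$$\sum_n|(n\delta)'(y)|^{s_0}\le C\varepsilon\lambda^{-s_0}r^{1-2s_0}\le C'\varepsilon\|\delta\|^{1-s_0}.$$
This is summable over $F$, because $s_0>2$. The first claim follows.

After multiplying by a fixed generator, we may consider only reduced words $h=\delta_0n_1\delta_1\cdots n_k\delta_k$ with $\delta_k\ne1$. For these,
$$\|h\|\ge\|h\hat0\|\ge c\|\delta_0\|\prod_j|(n_j\delta_j)'(y_j)|^{-1},\qquad y_j\in T,\quad y_k=0.$$
So the series with exponent $s_0$ is bounded uniformly in $w$.

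Each derivative here is at most $2^{-1/s_0}$, and also at most $Cr_{n_j}^2/\|\delta_j\|$. A bound on $\|h\|$ therefore bounds $k$, the norms $\|\delta_j\|$, and the numbers $1/r_{n_j}$. Working from $j=k$ downwards, it also bounds the points $n_j^{-1}\infty$, by (2.1). By Proposition 3.3(c), this leaves finitely many $h$, independently of $w$. Uniform convergence for $s>s_0$ follows. ∎

Fix such an $\varepsilon$, fix $s\in(s_0,3)$, and return to the original coordinates. Let $E_w$ be the closure of $\mathcal E'\cup\bigcup_{h\notin F}\rho_w(h)\mathcal E$. It contains $\Lambda(\rho_wH)$.

**Lemma 4.4.** *Let $w=\pi(1)$ be admissible.*

*(a) We have $E_w\subset\Lambda(\rho_wH)\cup\rho_w(H)\mathcal E$. The set $\Lambda(\rho_wH)$ is covered by countably many translates of $\mathcal E$ and countably many sets of dimension at most $s_0$.*

*(b) Put $w_i=\pi f^i\beta_{k,l}(1)$ and $C=C_{k,l}$. Then $w_i\to w$, and the sets $E_{w_i}$ accumulate only in $E_w\cup C$. If $h_i$ leaves every finite subset of $H$, then $\rho_{w_i}(h_i)$ diverges, with attracting and repelling points in $E_w\cup C$.*

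*(c) Every point of $C$ is a limit of points of $\Lambda(\rho_{w_i}H)$.*

*Proof.* Let $D_\lambda\in PSL_2(\mathbb R)$ be the dilation by $\lambda$. We first show that if $\delta_i\in F$ diverges, then $\delta_ig_{w_i}T$ accumulates only in $\mathcal E'\cup C$.

Let $z=\lim\delta_ig_{w_i}y_i$ with $y_i\in T$. If $y_i$ is bounded, then $z\in\Lambda(F)$. Otherwise write $y_i=D_{\lambda_i}y_i'$, with $\lambda_i\to\infty$ and $y_i'$ tending to a point of $L_0$ of norm $1$. The elements $\delta_ig_{w_i}D_{\lambda_i}$ stay at bounded distance from $F$. If they diverge, then again $z\in\Lambda(F)$. If they converge, then $z\in C(\lim\delta_ib,\lim\delta_iw_i)\subset\mathcal E$.

This last circle joins $J(u)$ to $J(v)$ only if $\delta_i^{-1}$ is a prefix of the word of $w_i$ that ends between the letters $u^{-1}$ and $v$. As $\delta_i$ diverges, this place lies in the new block, and the circle is $C$. For that choice of $\delta_i$ we have $\delta_ig_{w_i}=k_iD_{\lambda_i}$, with $k_i\bar L_0\to C$ and $\lambda_i\to0$. So Proposition 3.3(b) gives (c).

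Now consider points $\rho_{w_i}(h_i)x_i$ with $x_i\in\mathcal E$ and $h_i=\delta_0n_1\delta_1\cdots n_r$. Pass to a subsequence in which each syllable is constant or diverges, and use (4.2). There are four cases.

1. The word is constant. Then the limit lies in $\rho_w(h)\mathcal E$.
2. The first divergent syllable is in $N$. By (2.1), the limit lies in a translate of $\Lambda(g_wNg_w^{-1})$.
3. The first divergent syllable is in $F$. By the above, the limit lies in $\mathcal E'\cup C$ or in $\rho_w(h)\mathcal E$ with $h\notin F$.
4. The words converge to an infinite word.

In the last case, use the coordinates of Lemma 4.3 and put $h=n_1\delta_1\cdots n_j$. The set $h(S^3\setminus T^+)$ contains limit points and lies in the ball of radius $9r_h^2$ about $h\infty$. Moreover
$$r_{h\delta n}^2=r_h^2\,|(n^{-1}\delta^{-1})'(h^{-1}\infty)|.$$
For fixed $n_1$, the sum of $r_h^{2s_0}$ over these words is therefore at most $2^{1-j}$. Hence the limit lies in $\Lambda(\rho_wH)$, and all such limits lie in countably many sets of dimension at most $s_0$.

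This proves the statement about $E_{w_i}$. The same argument with $w_i=w$ proves (a). Divergence in (b) follows from Lemma 4.3. An attracting point of $\rho_{w_i}(h_i)$ is a limit of points of $\Lambda(\rho_{w_i}H)$, so it lies in $E_w\cup C$. The same holds for the inverses. ∎

## 5. Filling the sphere with magnified circles

Let $\ell=C(0,\infty)$, and let $\xi\in\ell$ be the point with $\zeta=i$, $t=0$. Take $w=1$. The proof of Lemma 4.4 shows that $E_1$ lies in $\mathcal E'\cup Fg_1T$. By (4.2), $\xi\notin E_1$. So there are open balls $D_1,D$ about $\xi$, with $\bar D_1\subset D$, such that $\bar D$ is disjoint from $E_1$ and from its other $\rho_1(H)$-translates.

We now change coordinates so that $\xi=0$ and $\ell$ is tangent there to $L=\mathbb R\times\{0\}$. Let $a$ be the dilation by a number $\mu>1$ such that $1/\log\mu$, $1/\log\lambda_u$ and $1/\log\lambda_f$ are rationally independent.

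Put $Q=i\mathbb R\times\mathbb R$. The real circles $L_q=qL\cup\{\infty\}$, $q\in Q$, will be called *leaves*. Their finite parts foliate $\mathcal H$. The *shadow* of a set is its projection to $Q$ along the leaves. Define the compact sets
$$\mathcal L=\bar L\cup\bigcup_{j\ne0}a^j\ell,\qquad\mathcal L_q=\mathcal L\cup\bigcup_{j\in\mathbb Z}a^jL_q.$$

We may choose the coordinates so that $\bar L\subset D_1$, $\infty\notin\ell$, and
$$C\cap\mathcal L=\emptyset,\qquad C\cap a^jC=\emptyset\quad(j\ne0)\tag{5.1}$$
for all block circles $C$.

To see this, send $\xi$ to $\infty$, make $\ell=\bar L$, and move the whole configuration by a translation $c$. The condition $\bar L\subset cD_1$ holds on an open set of $c$. The equation $a^j(cp)=cp'$ is equivalent to $x^{-1}a^j(x)=p^{-1}p'$, where $x=cp$. The map $x\mapsto x^{-1}a^j(x)$ is a diffeomorphism of $\mathcal H$. So for $p,p'$ on given curves, the solutions $c$ form a smooth image of a surface. The same is true of the condition that $cC$ meets $L$. Almost every $c$ avoids these countably many null sets.

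**Lemma 5.2.** *There is a non-empty open set $\mathcal A\subset Q\setminus\{0\}$, invariant under all dilations, with the following property. For each $q\in\mathcal A$ there are block circles $C_i\to\ell$ and integers $j_i$ such that $a^{j_i}C_i\to L_q$, and the sets $\bigcup_{j\ne0}a^jC_i$ accumulate only in $\mathcal L_q$. The same $\mathcal A$ works for every positive power of $a$.*

*Proof.* For small $x,y$, the circle $C(x,-1/y)$ crosses $Q$ near $0$ at a point $(iY,t)$. By simple transitivity, $(x,y)\mapsto(Y,t)$ is a local diffeomorphism. The circles with $x=y$ are the images of $\ell$ under $SO(2)$, and the $SO(2)$-orbit of $\xi$ is Legendrian. Hence
$$t=A(x-y)+O(x^2+y^2),\qquad Y=By+O(|x-y|+y^2),\qquad AB\ne0.$$

For $C_{k,l}$ we have $y=u^k(-1)$ and $x=u^kf^{-l}u(-1)$. So $y\sim c_1\lambda_u^{-k}$ and $x-y\sim c_2\lambda_u^{-k}\lambda_f^{-l}$, with $c_1c_2\ne0$. If $\lambda_u^k\lambda_f^{-l}\to\nu$, then
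$$(\lambda_u^kY,\ \lambda_u^{2k}t)\to(B',\ A'\nu+A''),\qquad A'B'\ne0.$$
By Kronecker's theorem, the pairs $(\lambda_u^k\lambda_f^{-l},\ \mu^j\lambda_u^{-k})$ accumulate at every point of $\mathbb R_+^2$. Let $\mathcal A$ consist of all dilates of the points $(iB',A'\nu+A'')$ with $\nu>0$. Then for $q\in\mathcal A$ there are block circles $C_i\to\ell$ whose crossing points $q_i$ satisfy $a^{j_i}q_i\to q$.

Write $C_i=q_im_i\bar n_i\bar L$. Here $m_i\to1$ fixes $0$ and $\infty$, and $\bar n_i$ is a bounded sequence of unipotent elements fixing $0$. Then
$$a^jC_i=(a^jq_i)\,m_i\,(a^j\bar n_ia^{-j})\bar L,$$
and $a^j\bar n_ia^{-j}\to1$ as $j\to+\infty$. So if $j\to+\infty$ and $j-j_i$ is constant, the limit is a circle $a^{j-j_i}L_q$. If $j\to+\infty$ and $j-j_i\to-\infty$, the limit is $\bar L$. If $j-j_i\to+\infty$, the circles shrink to $\infty$, because $0\notin L_q$. For bounded $j$ the limits are the circles $a^j\ell$, and for $j\to-\infty$ the circles shrink to $0$. ∎

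Put $\Gamma=H*\langle a\rangle$, extend $\rho_w$ to $\Gamma$, and let
$$\Sigma(w)=\sum_{\gamma\in\Gamma}\|\rho_w(\gamma)\|^{-s}.$$
Since $\Gamma$ is torsion-free, $\rho_w$ is discrete and faithful whenever $\Sigma(w)<\infty$. From now on distances and derivatives refer to a visual metric on $S^3$. The derivative of $g$ at a null vector $x$ is then $\|x\|/\|gx\|\ge1/\|g\|$.

A *state* consists of an admissible $w$ with $\Sigma(w)<\infty$ and disjoint compact sets $X\supset E_w$ and $X'\supset\mathcal L$ such that
$$\rho_w(h)X'\subset X\quad(h\in H\setminus\{1\}),\qquad a^jX\subset X'\quad(j\ne0).$$
In a state, divergent sequences of reduced words beginning in $H$ have attracting points in $X$. Those ending in $H$ have repelling points in $X$. The same holds for $\langle a\rangle$ and $X'$.

We prepare an initial state. Choose a closed disc $K_0\subset\mathcal A$ in a small neighbourhood of $0$ whose leaves lie in $D_1$. Choose an open ball $V$ with $\bar V\subset D_1$ disjoint from $\ell$, $\bar L$ and $K_0L$. Replace $a$ by a high power. Then the following hold.

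- The sets $a^j(S^3\setminus D)$ for $j\ne0$, the sets $a^j\bar V$, and the sets $\mathcal L_q$ for $q\in K_0$ all lie in $D_1$.
- The sets $a^j\bar V$ are pairwise disjoint, and $\bar V$ misses $\ell\cup\mathcal L_q$ for $q\in K_0$.
- The sum of $\sup_{D_1}|(a^j\rho_1(h))'|^s$ over $j\ne0$ and $h\ne1$ is less than $1$.

Thus $(1,\,S^3\setminus D,\,\bar D_1)$ is a state.

**Lemma 5.3.** *For each state $(w,X,X')$ there is a state $(w,U,U')$ such that the interior of $U$ contains $X$ and all $\rho_w(h)U'$ with $h\neq1$, and the interior of $U'$ contains $X'$ and all $a^jU$ with $j\neq0$.*

*Proof.* For a reduced word $\gamma$ of syllable length $m$, let $X_\gamma$ be $X'$ if $\gamma$ ends in $H$, and $X$ otherwise. Let $O_\gamma$ be the closed $\eta(1-2^{-m-1})$-neighbourhood of $X_\gamma$.

Let $U$ be the union of the closed $\eta/2$-neighbourhood of $X$ and the sets $\rho_w(\gamma)O_\gamma$ with $\gamma$ beginning in $H$. Define $U'$ in the same way. As $\gamma$ diverges, these sets shrink to points of $X$ or $X'$ respectively. So $U$ and $U'$ are compact, and they are disjoint for small $\eta$. The inclusions into the interiors hold because the radii increase with $m$. ∎

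The next statement adds one magnified circle to the limit set.

**Proposition 5.4.** *Let $(w,X,X')$ be a state, let $q\in\mathcal A$ satisfy $\mathcal L_q\subset X'$, and let $\eta>0$. Let $C$ be any sufficiently late circle of the sequence in Lemma 5.2, and let $K\subset X'$ be a compact set disjoint from $C$. Then there is a state $(w',Y,Y')$ such that:*

- *$|w'-w|<\eta$ and $\Sigma(w')<\Sigma(w)+\eta$;*
- *$K\subset Y'$;*
- *$L_q$ lies in the $\eta$-neighbourhood of $\Lambda(\rho_{w'}\Gamma)$.*

*Proof.* Take $(U,U')$ from Lemma 5.3. For late $C$, all the circles $a^jC$ with $j\ne0$ lie in $U'$, and one of them is $\eta/2$-close to $L_q$. Put
$$X_1=U\cup C,\qquad X_1'=K\cup\mathcal L\cup\bigcup_{j\ne0}a^jX_1\subset U'.$$
The circle $C$ misses $a^jU$, because $a^{-j}C\subset U'$. With (5.1), this shows that $X_1\cap X_1'=\emptyset$. So $(w,X_1,X_1')$ is a state. Apply Lemma 5.3 to it, obtaining $(Y,Y')$.

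Let $w_i$ be the sequence of Lemma 4.4 for the block of $C$. The interior of $Y$ contains $E_w\cup C$. Hence for large $i$ we have $E_{w_i}\subset Y$, and for all $h\ne1$,
$$\rho_{w_i}(h)Y'\subset Y,\qquad\sup_{Y'}|\rho_{w_i}(h)'|\le C_1\|\rho_{w_i}(h)\|^{-1},$$
with $C_1$ independent of $i$ and $h$.

Let $\Sigma_m(w)$ be the sum of $\sup_{Y'}|\rho_w(\gamma)'|^s$ over the reduced words $\gamma=a^{j_1}h_1\cdots a^{j_m}h_m$. These sums are submultiplicative in $m$. Since $\Sigma(w)<\infty$, some $\Sigma_m(w)$ is less than $1$. By the uniform convergence in Lemma 4.3, each $\Sigma_m(w_i)$ converges uniformly in large $i$ and tends to $\Sigma_m(w)$. So the sums $\Sigma_m(w_i)$ decay geometrically in $m$, uniformly in large $i$.

Every non-trivial element of $\Gamma$ takes the above form after multiplication by at most one fixed letter on each side. It follows that $\Sigma(w_i)\to\Sigma(w)$. By Lemma 4.4(c), we may take $w'=w_i$ for large $i$. ∎

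To use this proposition for a dense set of $q$, we must let the new circles pass through the regions occupied by the old ones. This is where we need the exponent to be less than $3$.

**Lemma 5.5.** *Let $(w,X,X')$ be a state. Then $\Lambda(\rho_w\Gamma)$ has measure zero. For almost every $q\in Q$, there is a state $(w,X_1,X_1')$ with $\mathcal L_q\subset X_1'$.*

*Proof.* We omit $\rho_w$ from the notation. Put $\Xi=\Lambda(\Gamma)\cup\Gamma(\mathcal E\cup\bar L)$.

A limit point of $\Gamma$ either lies in a translate of $\Lambda(H)\cup\{0,\infty\}$, or lies in $\gamma X'$ for infinitely many words $\gamma$ ending in $H$. The diameter of $\gamma X'$ is $O(\|\gamma\|^{-1})$, so the points of the second kind form a set of dimension at most $s$.

The shadow of a Cygan ball of radius $r$ has area $O(r^3)$. So sets of dimension less than $3$ have null shadows. Translates of $\mathcal E$ and $\bar L$ also have null shadows, since their Riemannian dimension is less than $2$. By Lemma 4.4(a), the shadow of $\Xi$ is null. Hence $\Lambda(\Gamma)$ is null, and almost every $L_q$ meets $\Xi$ only at $\infty$.

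Next fix $\gamma\notin\langle a\rangle$, so that $\gamma\infty\ne\infty$. Let $\sigma_q$ be the antiholomorphic involution fixing $L_q$. If $\gamma L_q$ meets $L_q$, then $\sigma_q\gamma\sigma_q\gamma^{-1}$ has a null eigenvector with eigenvalue of modulus one. It therefore has a repeated eigenvalue. Its discriminant is a real-analytic function of $q$. This function is not identically zero, because for large $q$ the two circles are small and far apart, and the product is loxodromic. So almost every $q$ also satisfies $\gamma L_q\cap L_q=\emptyset$ for all $\gamma\notin\langle a\rangle$. Fix such a $q$.

Let $X_0\supset E_w$ and $X_0'\supset\mathcal L$ be the smallest closed sets satisfying the inclusions of a state. They lie in $X$ and $X'$ respectively. They consist of translates of $E_w$ and $\mathcal L$ together with limit points, so they lie in $\Xi$. In particular, $\mathcal L_q$ is disjoint from $X_0$.

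Add to $X_0$ the circles $\gamma L_q$ with $\gamma$ beginning in $H$, and add to $X_0'$ all the other circles $\gamma L_q$. For divergent words $\gamma$ ending in $H$, the sets $\gamma\mathcal L_q$ shrink to limit points. So the enlarged sets are compact. They satisfy the required inclusions, and they are disjoint by the choice of $q$. ∎

We now apply Proposition 5.4 repeatedly, starting from the initial state. This gives points $q_k$ and states with parameters $w_k$.

Attracting fixed points of loxodromic elements are dense in the limit set and vary continuously. We can therefore choose the successive numbers $\eta$ so small that $w_k$ converges to some $w_\infty$, the sums $\Sigma(w_k)$ stay bounded, and each $L_{q_k}$ lies in the $1/k$-neighbourhood of $\Lambda(\rho_{w_\infty}\Gamma)$. By Fatou's lemma, $\Sigma(w_\infty)<\infty$. So $\rho_{w_\infty}$ is discrete and faithful, with exponent at most $s<3$. Its limit set contains $L_q$ for every accumulation point $q$ of the sequence $q_k$.

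By Lemma 5.5, we may choose the $q_k$ dense in $\mathcal A$. The limit set then contains the open set $\mathcal AL$, so it is all of $S^3$. A geometrically finite group with limit set $S^3$ is a lattice and has exponent $4$. Together with Lemma 3.2, this proves:

**Theorem 5.6.** *There are a group $\Gamma$, which is a free product of finitely many copies of $\mathbb Z$ and $\mathbb Z^2$, and discrete faithful representations $\rho_k,\rho:\Gamma\to PU(2,1)$ with $\rho_k\to\rho$, such that every $\Lambda(\rho_k\Gamma)$ has measure zero and $\Lambda(\rho\Gamma)=S^3$. The group $\rho\Gamma$ has critical exponent less than $3$, so it is geometrically infinite.* ∎

A different choice of the $q_k$ keeps the ball $V$ in the discontinuity set.

**Theorem 5.7.** *The group $\Gamma$ has a discrete faithful representation in $PU(2,1)$ whose discontinuity set is non-empty and whose limit set has positive Lebesgue measure.*

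*Proof.* Along with the states, we construct compact sets $K_0\supset K_1\supset\cdots$, each of more than half the area of $K_0$. We require that the set $X'$ of the $k$-th state contains all $a^j\bar V$, and contains $\mathcal L_q$ for all $q\in K_k$. The initial state satisfies this.

Let $O_k$ be a sequence of open subsets of $Q$ in which each member of a countable base occurs infinitely often. Choose $q_k\in K_{k-1}$, and take it in $O_k$ if possible. By Lemma 5.2, we may choose the circle $C$ in Proposition 5.4 disjoint from all $a^j\bar V$.

The shadow of $C$ is a smooth closed curve that misses $0$, by (5.1). Only finitely many of its $\langle a\rangle$-translates meet $K_0$. Remove from $K_{k-1}$ a sufficiently thin open neighbourhood of these curves, obtaining $K_k$. Then apply Proposition 5.4, with $K$ the union of the sets $a^j\bar V$ and the sets $\mathcal L_q$ for $q\in K_k$.

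The set $K_\infty=\bigcap K_k$ has positive area, and each of its points is an accumulation point of the $q_k$. So $\Lambda(\rho_{w_\infty}\Gamma)$ contains $K_\infty L$, which has positive measure.

In each state, a reduced word $\gamma\notin\langle a\rangle$ maps $V$ into some $a^jX$, and this set is disjoint from $V$. Hence $\rho_{w_k}(\gamma)V\cap V=\emptyset$ for all $\gamma\ne1$. This condition passes to the limit, so $V\subset\Omega(\rho_{w_\infty}\Gamma)$. ∎

**Remark 5.8.** In both theorems the limit set has Hausdorff dimension $4$, while the critical exponent is less than $3$. So these two invariants can differ for finitely presented subgroups of $PU(2,1)$. Throughout the construction, the geometrically infinite factor $N$ is changed only by conjugation. An answer to Apanasov's question by this method would require a group like $N$ that is itself a limit of convex cocompact groups. We have not constructed such a group.
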